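# A local index formula for maximally hypoelliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the index of any Rockland operator on any closed filtered manifold as the integral of an explicit differential form built from the principal symbol and its inverse. We also prove the corresponding fixed-point formula. The same form computes the index of maximally hypoelliptic differential operators for arbitrary, possibly singular, Hörmander vector fields. In that case the manifold is replaced by a limit of cycles in a Grassmannian, concentrated on the sub-Riemannian tangent cones.

## 1. Introduction

The Atiyah–Singer theorem writes the index of an elliptic operator as the integral of an explicit expression in its principal symbol. Epstein and Melrose sought such a formula for the Heisenberg calculus, and the question makes sense for all maximally hypoelliptic operators. The best previous results are as follows.

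* **Contact manifolds.** After the K-theoretic solutions of van Erp [vE] and Baum–van Erp [BvE], Gorokhovsky and van Erp found a local formula [GvE1]. They carried it over to the extended Heisenberg calculus [GvE2] and to compact group actions [GvE3]. Their method uses the algebra of the Heisenberg group and a reduction to Toeplitz operators.
* **Filtered manifolds.** The general theorems, due to Mohsen [Mo1] and Ewert [Ew], are K-theoretic. Goffeng and Kuzmin [GK] obtain a cohomological formula when the osculating groups are mutually isomorphic and have flat generic orbits. It requires a non-canonical lift of the symbol class. Perrot and Rodsphon [PR] treat foliations, where the osculating groups are abelian.
* **Singular structures.** Androulidakis, Mohsen and Yuncken [AMY] characterised maximal hypoellipticity. Mohsen [Mo2] then proved a K-theoretic index theorem. Using it requires inverting a localized Connes–Thom isomorphism.

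To our knowledge, no integrand explicit in the principal symbol was known for general filtered manifolds or for singular structures. We define one form ω and prove three theorems.

* **Theorem A** is a local index formula on every closed filtered manifold, with no hypothesis on the osculating groups.
* **Theorem B** is a formula for arbitrary weighted Hörmander systems.
* **Theorem C** is a fixed-point formula on every closed filtered manifold.

When the group law varies from point to point, the symbol algebra need not have a connection by derivations. We therefore let symbols act on a small ball, and localize their traces by commutators with step functions. The proofs use no representation theory and no earlier index theorem.

Several ingredients are borrowed. The idempotent is that of Connes and Moscovici [CM]. Commutators with step functions come from the Kubo formula [ASS] and from Roe's coarse cocycles [Ro]. The odd parameters are an infinitesimal form of Lusztig's twisting by flat line bundles. The Grassmannian description of tangent cones is Mohsen's [Mo3], and the limit cycle is an instance of MacPherson's graph construction (see [HL]).

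## 2. The form and the main theorems

### 2.1 Operators

On a manifold, let $\mathcal S$ be the properly supported operators with smooth kernel. Let $\mathcal P$ be the properly supported operators whose kernel is smooth off the diagonal and which, together with their transposes, preserve $C^\infty$. Then $\mathcal P$ is an algebra and $\mathcal S$ is an ideal.

Consider a set of operators supported in a fixed proper set.

* It is *bounded in $\mathcal S$* if the kernels are bounded in $C^\infty$.
* It is *bounded in $\mathcal P$* if the kernels are bounded in $C^\infty$ off the diagonal, and the operators and their transposes are equicontinuous on $C^\infty$.

We write $O(\lambda)$, respectively $O_{\mathcal S}(\lambda)$, for $\lambda$ times an element of a fixed bounded subset of $\mathcal P$, respectively $\mathcal S$. Products preserve boundedness, and a product with a factor $O_{\mathcal S}(1)$ is $O_{\mathcal S}(1)$.

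A family $T_b$ is $C^l$ in $\mathcal P$ (or $\mathcal S$) if $T_bu$ is $C^l$ in $b$ for smooth $u$, and the derivatives of $T_b$ up to order $l$ are locally bounded in $\mathcal P$ (or $\mathcal S$).

### 2.2 The index form

Let $B$ be a compact manifold, $V\subset B\times\mathbb R^N$ a subbundle of rank $n$, and $E_0,E_1$ complex vector bundles over $B$. For $b\in B$, our operators act on $E_{i,b}$-valued functions on the open unit ball $U_b\subset V_b$. An operator given on a larger set is restricted to $U_b$ by a properly supported cut-off of its kernel, equal to 1 near the diagonal and for $|v|,|v'|\le 3/4$.

Fix $\varepsilon>0$, small in terms of $N$. A *quadruple* consists of $C^2$ families $L:E_0\to E_1$ and $q:E_1\to E_0$ in $\mathcal P$, and $S_i:E_i\to E_i$ in $\mathcal S$, with kernels supported in $|v-v'|\le\varepsilon$. Its *defects* are
$$R_0=1-qL-S_0,\qquad R_1=1-Lq-S_1 .$$
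It is *exact* if both defects vanish. Put
$$e=\begin{pmatrix}S_0^2&S_0(1+S_0)q\\ S_1L&1-S_1^2\end{pmatrix},\qquad e_\infty=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$
For an exact quadruple, $e^2=e$.

A metric connection on $V$ and connections on $E_i$ define a connection $\nabla$ on functions on the balls. Pull everything back to the total space of $V^\perp$, whose points are pairs $(b,w)$. Choose a smooth function $h$ with $h=0$ on $(-\infty,-\varepsilon]$ and $h=1$ on $[\varepsilon,\infty)$. Let $\chi_j$ be multiplication by $h(w_j-v_j)$, for $1\le j\le N$.

Let $\tau_1,\dots,\tau_N$ be odd variables, anticommuting with each other and with 1-forms. Set $\mathbb A=\nabla+\sum\tau_j\chi_j$, so that
$$[\mathbb A,e]=\nabla e+\sum\tau_j[\chi_j,e],\qquad \mathbb A^2=\nabla^2+\sum(\nabla\chi_j)\tau_j .$$
Let $[\,\cdot\,]_\tau$ extract the coefficient $\alpha$ of the term $\alpha\,\tau_N\cdots\tau_1$. Let $\operatorname{Tr}$ be the integral over the diagonal of the matrix trace of a kernel. Define
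$$\boxed{\ \Theta=e\big(\mathbb A^2+[\mathbb A,e]^2\big)e,\qquad \Omega=\frac1{N!}\operatorname{Tr}\big[\Theta^N-e_\infty\mathbb A^{2N}\big]_\tau,\qquad \omega=\int_{V^\perp/B}\Omega\ }\tag{1}$$

By Lemma 1 below, $\Omega$ is a compactly supported $N$-form on $V^\perp$. We integrate with the fibre variables last and use the orientation of $V\oplus V^\perp=\mathbb R^N$. Thus $\omega$ is an $n$-form on $B$ twisted by the orientation bundle of $V$. It can be integrated over any closed $n$-manifold in $B$ along which $V$ is identified with the tangent bundle.

The expression (1) is a finite sum with no regularization. Its value at $b$ depends only on the 1-jet of the quadruple at $b$, and on $\nabla$, $h$ and the embedding of $V$ near $b$.

### 2.3 Filtered manifolds

Let $M$ be closed, of dimension $n$, with a filtration by subbundles $T^1M\subset\dots\subset T^rM=TM$ compatible with Lie brackets. The fibres of $V=\bigoplus T^iM/T^{i-1}M$ are the osculating groups, in exponential coordinates. A splitting identifies $V$ with $TM$. Embed $V$ in some $M\times\mathbb R^N$.

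Let $P$ be a Rockland operator in the calculus of [vEY], that is, an operator with invertible principal cosymbol. Let $L_x$ and $q_x$ be the convolution operators on the group $V_x$ given by the cosymbol and its inverse, cut off near the identity. We normalise so that a vector field $X$ in $T^iM$ gives the invariant field equal to $[X(x)]$ at $0$. With $S_0=1-qL$ and $S_1=1-Lq$ we obtain an exact quadruple over $M$.

**Theorem A.** $\displaystyle\operatorname{ind}P=\int_M\omega .$

If $V$ and the $E_i$ are trivial as vector bundles, we may take $N=n$ and $\nabla=d$. The formula becomes
$$\operatorname{ind}P=\frac1{n!}\int_M\operatorname{Tr}\Big[e\Big(de+\sum\tau_j[\chi_j,e]\Big)^{2n}\Big]_\tau .$$

As a check, suppose in addition that $P$ is classically elliptic. Then $e$ is a Fourier multiplier $\hat e(x,\xi)$. Since $\int(h(s-a)-h(s-a'))\,ds=a'-a$, integrating over translations replaces $[\chi_j,e]$ by $-i\partial_{\xi_j}\hat e$ and $\operatorname{Tr}$ by $(2\pi)^{-n}\int\operatorname{tr}\,d\xi$. We get
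$$\operatorname{ind}P=\frac1{(2\pi i)^n\,n!}\int_{T^*M}\operatorname{tr}\,\hat e\,(d\hat e)^{2n},$$
with orientation $dx_1d\xi_1\cdots dx_nd\xi_n$. This is the Atiyah–Singer formula for parallelizable $M$, in the form found in [ENN].

### 2.4 Hörmander systems

Let $X_1,\dots,X_p$ be smooth real vector fields on a closed $n$-manifold $M$, with positive integer weights $\nu_i\le r$. Assume that their iterated brackets of weight at most $r$ span $TM$. Let $E_0,E_1$ be Hermitian bundles with metric connections, and fix a positive density $\mu$.

For a word $I=(i_1,\dots,i_k)$ put $|I|=\sum\nu_{i_j}$ and $\nabla_I=\nabla_{X_{i_1}}\cdots\nabla_{X_{i_k}}$. Consider an operator of weighted order $m\ge1$, and put
$$D=\sum_{|I|\le m}a_I(x)\nabla_I,\qquad \mathcal D=\begin{pmatrix}0&D^*\\D&0\end{pmatrix}.$$
Assume that $D$ and $D^*$ are maximally hypoelliptic. By [AMY] (see also [Mo2, §1]), this is equivalent to injectivity of their principal symbols on the nonzero part of the Helffer–Nourrigat cone. It implies the following property, which is all we use.

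> **(MH)** If $u$ is a distribution with $\mathcal D^ku\in L^2$, then $Tu\in L^2$ for every differential operator $T$ of weighted order at most $km$.

Let $\mathfrak g$ be the free Lie algebra on generators $\xi_i$ of weights $\nu_i$, modulo all weights above $r$. Let $G$ be its group and $\delta_t$ its dilations. Substituting $X_i$ for $\xi_i$ in brackets of weight at most $r$ defines a linear map $\natural$ from $\mathfrak g$ to vector fields. Put $\natural_t=\natural\circ\delta_t$, and let $\natural_{t,x}:\mathfrak g\to T_xM$ be its value at $x$.

Identify $\mathfrak g$ with $\mathbb R^N$ by an inner product for which the grading is orthogonal and the unit ball is sufficiently small (Lemma 3). Let
$$B=M\times\operatorname{Gr}_n(\mathfrak g),$$
with tautological bundle $V$ and orthogonal projection $\Pi:\mathfrak g\to V$. For $a\in\mathfrak g$ define a vector field on the unit ball of $V$ by
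$$\hat a(v)=\Big(\Pi\,\frac{e^{\operatorname{ad}v}-1}{\operatorname{ad}v}\Big|_V\Big)^{-1}\Pi\,e^{\operatorname{ad}v}a .$$
The *model operator* at $(x,V)\in B$ is
$$\sigma_{x,V}=\sum_{|I|=m}a_I(x)\,\hat\xi_{i_1}\cdots\hat\xi_{i_k}.$$
If $\mathfrak h=V^\perp$ is a subalgebra, this is the principal symbol of $D$ at $x$ acting on $\exp(\mathfrak h)\backslash G$, in exponential coordinates.

For $0<t\le1$ put
$$\gamma_t(x)=\big(x,(\ker\natural_{t,x})^\perp\big),\qquad \Gamma_t=\gamma_t(M)\subset B .$$
Along $\Gamma_t$, the map $\natural_{t,x}$ identifies $V$ with $TM$. Let $Z$ be the set of limit points of $\Gamma_t$ as $t\to0$. At points of $Z$ the space $V^\perp$ is a subalgebra, by (4) below. The corresponding homogeneous spaces are the tangent cones of [Mo3].

A quadruple $(\sigma,q,S_0,S_1)$ over $B$ is *admissible* if its defects and their first derivatives are $O(\lambda_t)$ on $\Gamma_t$, where $\lambda_t\operatorname{vol}(\Gamma_t)\to0$. This condition involves only $\sigma$ and the vector fields.

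**Theorem B.**

1. Admissible quadruples exist, and for each of them
$$\operatorname{ind}D=\lim_{t\to0}\int_{\Gamma_t}\omega .$$
2. Suppose that $M$ and the $X_i$ are real analytic; the $a_I$ need only be smooth. Then $\Gamma_t$ converges to an integral cycle $[Z]$, twisted by the orientation of $V$, supported in $Z$ and independent of $D$. A quadruple is admissible exactly when its defects and their first derivatives vanish on $Z$. For any such quadruple,
$$\operatorname{ind}D=\int_{[Z]}\omega .$$

**Example.** On the torus take $X_1=\partial_x$ and $X_2=\sin x\,\partial_y$. Then $\mathfrak g$ is the Heisenberg algebra, and along $\Gamma_t$
$$V=\operatorname{span}\big(\xi_1,\ \sin x\,\xi_2+t\cos x\,[\xi_1,\xi_2]\big).$$
So $Z$ is the torus together with $\{0,\pi\}\times S^1\times\mathbb{RP}^1$. For $D=X_1^2+X_2^2+ia(x,y)\partial_y$, the model operator on $Z$ over $\sin x\neq0$ is the Euclidean Laplacian, whatever $a$ is. Yet the index depends on $a$ [Mo2, §1]. The extra components of $Z$ are therefore necessary.

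## 3. The form is closed

For the proofs we allow more general choices in (1).

* The connection may be locally of the form $d_b+\sum db_i\,A_i$, where the $A_i$ are smooth families of first-order operators with scalar principal symbol, preserving $E_0$ and $E_1$. Such connections form a convex set.
* The function $h$ may depend on $b$.
* We may replace $V^\perp$ by a Euclidean bundle $W$ of the same rank, and $w-v$ by a smooth map $F(b,w,v)\in\mathbb R^N$, so that $\chi_j=h(F_j)$.

In the last case we require, for some $c>0$,
$$|F|\ge c(|v|+|w|),\qquad|\partial_vF|\le 1/c\qquad\text{for }|v|\le c. \tag{2}$$
We then work on the ball $|v|<c$ and take $\varepsilon$ small in terms of $c$ and $N$.

**Lemma 1.**

1. The operator $[\Theta^N-e_\infty\mathbb A^{2N}]_\tau$ has a smooth kernel supported in $|v|,|v'|,|w|\le C\varepsilon$. It depends only on the data in that region.
2. If the defects and their first derivatives are $O(\lambda)$ at $b$, then $|d\omega(b)|\le C\lambda$. In particular, $\omega$ is closed for exact quadruples.

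*Proof.* (1) Write $e=e_\infty+s$ with $s\in\mathcal S$. Since $e_\infty$ commutes with $\mathbb A$, the expression $Y=\Theta^N-e_\infty\mathbb A^{2N}$ is a finite sum of words in
$$e_\infty,\quad s,\quad\nabla s,\quad\nabla^2,\quad\tau_j[\chi_j,s],\quad(\nabla\chi_j)\tau_j .$$
Each word has a letter involving $s$, so it is smoothing. Every letter moves supports by at most $C\varepsilon$. The letters containing $\tau_j$ are supported where $|F_j|\le C\varepsilon$. A word containing every $\tau_j$ is therefore supported where $|F|\le C\varepsilon$, and (2) gives the claim.

The same holds after permuting the letters or inserting a cut-off function. Hence $\operatorname{Tr}[\,\cdot\,]_\tau$ is a graded trace on such words.

(2) Write $T'=[\mathbb A,T]$ and $f=e^2-e$. Direct multiplication shows that each entry of $f$ is $S_0$ or $S_1$ times an element of the ideal generated by $R_0,R_1$. So $f$ and $f'$ are $O_{\mathcal S}(\lambda)$ at $b$.

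The kernel of the commutator of a function with a smoothing operator vanishes on the diagonal. Therefore
$$N!\,d\Omega=\operatorname{Tr}[\nabla Y]_\tau=\operatorname{Tr}[Y']_\tau=\operatorname{Tr}[(\Theta^N)']_\tau .$$
Compute modulo the ideal generated by $f$ and $f'$. Then $ee'\equiv e'(1-e)$, so $ee'e\equiv0$. The exact identities $e''=[\mathbb A^2,e]$ and $(\mathbb A^2)'=0$ give $\Theta'\equiv e'\Theta+\Theta e'$. Hence
$$(\Theta^N)'\equiv e'e\,\Theta^Ne+e\,\Theta^Ne\,e' .$$
By cyclicity and $ee'e\equiv0$, the form $d\Omega$ is a finite sum of traces of words containing $f$ or $f'$. Each is bounded by $C\lambda$. Now integrate over $w$. ∎

By Stokes' theorem, $\int_M\omega$ is unchanged by homotopies of exact quadruples and of the auxiliary choices.

## 4. The formula at a fixed scale

**Proposition 2.** Let $P\in\mathcal P(M)$ be invertible modulo $\mathcal S(M)$. Let $V\subset M\times\mathbb R^N$, and let $\phi_x:U_x\to M$ be a smooth family of open embeddings with $\phi_x(0)=x$. Identify $V$ with $TM$ by $d\phi_x(0)$, and identify $\phi_x^*E_i$ smoothly with $U_x\times E_{i,x}$.

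If an exact quadruple over $M$ has $L_x=\phi_x^*P$ modulo a $C^2$ family in $\mathcal S$, then $\int_M\omega=\operatorname{ind}P$.

*Proof.* **Step 1: the operators.** Let $Q$ be a parametrix of $P$. The identity
$$q-\tilde q=(1-\tilde qL)q-\tilde q(1-Lq)\tag{3}$$
shows that $q_x=\phi_x^*Q$ modulo $\mathcal S$. The permitted pairs $(L,q)$ thus form a convex set, as do the functions $h$.

By homotopy invariance we may take $\varepsilon$ as small as we like. We may also cut off $P$ and $Q$ very near the diagonal, and assume that $L_x=\phi_x^*P$ and $q_x=\phi_x^*Q$ on $|v|\le1/2$. Near $v=0$, the operator $e_x$ is then the pull-back of a single idempotent $e$ on $M$. By the usual trace formula [AB],
$$\operatorname{Tr}(e-e_\infty)=\operatorname{Tr}(1-QP)^2-\operatorname{Tr}(1-PQ)^2=\operatorname{ind}P .$$

The map $(x,v)\mapsto(x,y)=(x,\phi_x(v))$ identifies the ball bundle with an open subset of $M\times M$. Replace $\nabla$ by differentiation in $x$ with $y$ fixed. Then $\nabla^2=0$ and $\nabla e=0$.

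**Step 2: the step functions.** Replacing $\mathbb R^N$ by $\mathbb R^{N+1}$ does not change $\omega$. Indeed, $\chi_{N+1}=h(w_{N+1})$ is constant on each ball. So $\mathbb A^2$ increases by $dh\,\tau_{N+1}$ and $\Theta$ by $e\,dh\,\tau_{N+1}$. Thus $\Omega$ becomes $\Omega\wedge dh(w_{N+1})$, and $\int dh=1$.

Choose an embedding $\iota:M\to\mathbb R^{N'}$ and add $N'$ coordinates. The linear maps
$$\ell_s(v)=\big((1-s)v,\ s\,d\iota\,d\phi_x(0)v\big),\qquad0\le s\le1,$$
are injective. Deform first through $W=(\ell_sV)^\perp$ and $F=w-\ell_sv$. At the end, $W$ is the normal bundle of $\iota(M)$ in $\mathbb R^{N+N'}$. Deform next through
$$F=w-s^{-1}\big(\iota\phi_x(sv)-\iota(x)\big),\qquad 0\le s\le1 .$$
Both homotopies satisfy (2) with a constant independent of $\varepsilon$.

Rename $N+N'$ as $N$. We have reached $F=z-\iota(y)$, where $z=\iota(x)+w$ is the orientation-preserving tubular coordinate.

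**Step 3: the computation.** Let $h_j$ be multiplication by $h'(z_j-\iota_j(y))$. Then
$$\mathbb A^2=\sum h_j\,dz_j\,\tau_j,\qquad[\mathbb A,e]=\sum\tau_j[\chi_j,e].$$
The two terms of $\Theta$ have degrees 1 and 2 in $\tau$. Only the first can contribute to the part of $\Theta^N$ of degree $N$. Summing over orderings $(j_1,\dots,j_N)$ of $1,\dots,N$, we get
$$\Omega=\frac1{N!}\sum\operatorname{Tr}\big(e\,h_{j_1}e\cdots e\,h_{j_N}e-e_\infty h_1\cdots h_N\big)\,dz_1\cdots dz_N .$$

These operators, regarded on all of $M$, are supported where $|z-\iota(y)|\le C\varepsilon$. We may therefore take the traces on $M$ and integrate over all $z\in\mathbb R^N$. Each $z_j$ occurs in exactly one factor, and $\int h_j\,dz_j=1$. Hence
$$\int_M\omega=\operatorname{Tr}(e^{N+1}-e_\infty)=\operatorname{ind}P .\qquad∎$$

## 5. Proof of Theorem A

We use the following facts from [vEY] and [DH, §3].

* The tangent groupoid has fibre $M$ over $(x,t)$ for $t>0$, and fibre the group $V_x$ over $(x,0)$. A splitting and a graded connection give smooth fibre coordinates $\phi_{x,t}(v)=\exp_x(\delta_tv)$, extending to the identity of $V_x$ at $t=0$.
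* An operator $P$ of order $m$ extends to an essentially homogeneous kernel $\mathbb P$ on this groupoid. Its restriction to $t>0$ is $t^mP$ modulo smoothing operators, and its restriction to $t=0$ represents the cosymbol.
* Such kernels are smooth off the units, act on smooth functions by convolution, and are closed under products and transposes.
* A Rockland operator $P$ has a parametrix $Q$ of order $-m$.

Let $\mathbb Q$ extend $Q$. Then $1-\mathbb{QP}$ and $1-\mathbb{PQ}$ are smooth on the whole groupoid. Indeed, an essentially homogeneous kernel that is smooth at $t=1$ has zero cosymbol. Modulo a smooth kernel, it is then $t$ times a kernel of one lower order, again smooth at $t=1$. Iterate, and use that kernels of sufficiently negative order are $C^k$ [vEY].

Cut off $\mathbb P$ and $\mathbb Q$ near the units. Choose $t_0>0$ so that $\phi_{x,t}$ embeds the unit ball for $0<t\le t_0$. In these coordinates, convolution on the fibres gives an exact quadruple over $M\times[0,t_0]$.

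At $t=t_0$ its form integrates to $\operatorname{ind}P$, by Proposition 2. At $t=0$ it is a quadruple as in §2.3, and any two of those are joined by a linear homotopy of $(L,q)$. Lemma 1 finishes the proof. ∎

## 6. Proof of Theorem B

In the singular case the rescaled operators have no continuous limit over $M$. We show that they form a smooth family over $B\times[0,1]$, that they have uniformly bounded parametrices, and that the parametrices can be chosen differentiably.

### 6.1 Charts

For $v$ in the unit ball of $(\ker\natural_{t,x})^\perp$ put $\phi_{x,t}(v)=\exp(\natural_tv)x$. These are versions of the scaling charts of [NSW]. Trivialise $E_i$ by parallel transport along $s\mapsto\exp(s\natural_tv)x$. Put
$$K=\{(\gamma_t(x),t):x\in M,\ 0<t\le1\}\subset B\times[0,1].$$

**Lemma 3.** After multiplying the inner product on $\mathfrak g$ by a large constant, the following hold.

1. Each $\phi_{x,t}$ is an open embedding.
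2. There is a smooth family $L$ of differential operators over $B\times[0,1]$ that equals $\sigma$ at $t=0$ and $\phi_{x,t}^*(t^mD)$ on $K$.
3. Uniformly in $(x,t)$, the fields $\phi_{x,t}^*\natural_ta$ and the connection forms are bounded in $C^\infty$. Constant unit fields are combinations of these fields with coefficients bounded in $C^\infty$. Also $\phi_{x,t}^*\mu=c_{x,t}e^{\varphi}dv$, with $c_{x,t}$ constant and $\varphi$ bounded in $C^\infty$.

*Proof.* There is a smooth family of bilinear maps $\beta$ such that
$$[\natural_ta,\natural_ta'](y)=\natural_{t,y}\big([a,a']+t\beta_{y,t}(a,a')\big).\tag{4}$$
To see this, let $a,a'$ be homogeneous of total weight $k$. If $k\le r$, take $\beta=0$. If $k>r$, write $[\natural a,\natural a'](y)=\natural_{1,y}u(y)$ with $u$ smooth, and take $t\beta=t^k\delta_t^{-1}u$.

Let $\Phi_s$ be the flow of $\natural_tv$, for $v\in\mathfrak g$. Define $A_s\in GL(\mathfrak g)$ and $J$ by
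$$A_0=1,\qquad\partial_sA_s=A_s\big(\operatorname{ad}v+t\beta_{\Phi_s(x),t}(v,\cdot)\big),\qquad J=\int_0^1A_s\,ds .$$
These are smooth in $(x,v,t)$, including at $t=0$, where $A_s=e^{s\operatorname{ad}v}$. Also $\|J-1\|\le C|v|$.

By (4), the map $(d\Phi_s)_x^{-1}\natural_{t,\Phi_s(x)}$ solves the same linear equation as $\natural_{t,x}A_s$, so they are equal. The variation formula for flows then gives
$$\natural_{t,\Phi_1(x)}\,a=(d\Phi_1)_x\,\natural_{t,x}A_1a,\qquad (d\phi_{x,t})_v\,u=(d\Phi_1)_x\,\natural_{t,x}Ju .$$
So $\phi_{x,t}$ is a local diffeomorphism on a ball of uniform radius, and
$$\phi_{x,t}^*\natural_ta=\tilde a:=(\Pi J|_V)^{-1}\Pi A_1a .\tag{5}$$

The right side is defined and smooth for all $(x,V,t)\in B\times[0,1]$, and equals $\hat a$ at $t=0$. The pull-backs of $a_I$ and of the connection forms under $v\mapsto\Phi_1(x)$ are smooth in $(x,v,t)$. At $t=0$ they equal $a_I(x)$ and $0$. Substituting these and (5) into $t^mD$ proves (2).

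For (3), note that $\tilde a(v)=u$ when $a=A_1^{-1}Ju$. The Jacobian of $\phi_{x,t}$ is a constant times the Jacobian of $\Phi_1$ at $x$ times $\det(\Pi J|_V)$.

For (1), note that $\tilde a(0)=a$ for $a\in V$. By the inverse function theorem with compact parameters, any two sufficiently small $v_1,v_2$ are joined by the time-one flow of some $\tilde a$ with $a$ uniformly small. If $\phi_{x,t}(v_1)=\phi_{x,t}(v_2)$, the image of this path is a short orbit of period one of a $C^1$-small vector field. A nonconstant periodic orbit of a $\lambda$-Lipschitz field in $\mathbb R^n$ has period at least $2\pi/\lambda$ [Yo]. So the orbit is constant. Since $\phi_{x,t}$ is an immersion, $v_1=v_2$. ∎

### 6.2 Uniform parametrices

**Lemma 4.** The operator $D$ is invertible in $\mathcal P(M)/\mathcal S(M)$. For $a\in K$ there are $q_a=O(1)$ such that $1-q_aL_a$ and $1-L_aq_a$ are $O_{\mathcal S}(1)$.

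*Proof.* By (MH), $L^2$ solutions of $\mathcal Du=\pm iu$ are smooth, hence zero. So $\mathcal D$ is essentially self-adjoint. Again by (MH), its smooth vectors are the smooth sections. The closed graph theorem gives
$$\|Tu\|\le C(\|\mathcal D^ku\|+\|u\|)\qquad\text{for $T$ of weighted order at most }km.\tag{6}$$
Put $\mathcal D_t=t^m\mathcal D$, $\Lambda=(1+\mathcal D_t^2)^{1/2m}$ and $\|u\|_s=\|\Lambda^su\|$. All constants below are independent of $(x,t)$.

Say that a family $T$ has *uniform order $k$* if $T=\sum_{|I|\le k}c_I\,t^{|I|}\nabla_I$, where $t^{|I'|}\nabla_{I'}c_I$ is uniformly bounded for every word $I'$. Uniform orders add under products and are preserved by adjoints.

**Step 1.** We claim that if $T$ has uniform order $k$, then
$$\|Tu\|_{s-k}\le C_s\|u\|_s\qquad\text{for all real }s.\tag{7}$$
Let $\mathcal E_j$ be the spectral projection of $\Lambda$ for $[2^j,2^{j+1})$, and let $A=\nabla_I^*\nabla_I$. For smooth $u$ the sequence $\|A^iu\|$ is log-convex, so
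$$\|\nabla_Iu\|^2\le\|Au\|\,\|u\|\le\|A^mu\|^{1/m}\|u\|^{2-1/m}.$$
If $u=\mathcal E_ju$, then (6) gives $\|A^mu\|\le C(2^j/t)^{2m|I|}\|u\|$. Hence $\|T\mathcal E_j\|\le C2^{jk}$.

Apply this to $(1+\mathcal D_t^2)^{a}T$ and $(1+\mathcal D_t^2)^{a}T^*$, for any integer $a\ge0$. We get
$$\|\mathcal E_iT\mathcal E_j\|\le C_a\,2^{jk-2ma|i-j|}.$$
Schur's test gives (7).

**Step 2.** Put $Q_t=(1-e^{-\mathcal D_t^2})/\mathcal D_t$. It is self-adjoint, odd for the grading, and uniformly bounded in each norm $\|\cdot\|_s$. Call a family *uniformly smoothing* if it is uniformly bounded from $\|\cdot\|_{-s}$ to $\|\cdot\|_s$ for every $s$. The family $e^{-\mathcal D_t^2}$ is uniformly smoothing.

Transfer fixed cut-off functions $\psi$ from the ball to $M$ by $\phi_{x,t}$. By Lemma 3 they have uniform order 0, and $[\mathcal D_t,\psi]$ has uniform order $m-1$. Let $\psi'=1$ near $\operatorname{supp}\psi$. From (7) and $\|u\|_{s+m}^2=\|u\|_s^2+\|\mathcal D_tu\|_s^2$ we get
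$$\|\psi u\|_{s+1}\le\|\psi\mathcal D_tu\|_{s+1-m}+C\|\psi'u\|_s .$$

Take $u=Q_t\psi_2f$, with $\psi$ supported away from $\operatorname{supp}\psi_2$. Then $\psi\mathcal D_tu=-\psi e^{-\mathcal D_t^2}\psi_2f$. Iterating the inequality shows that $\psi_1Q_t\psi_2$ is uniformly smoothing whenever $\psi_1,\psi_2$ have disjoint supports. The same argument with $t=1$ and cut-offs on $M$ shows that $Q_1\in\mathcal P(M)$. This proves the first assertion.

**Step 3.** Divide $\mu$ by $c_{x,t}$, which changes no operator norm. By Lemma 3, $\partial_v^\alpha\circ\psi$ has uniform order $r|\alpha|$, and $\phi_{x,t}^*\mathcal D_t$ has coefficients bounded in $C^\infty$. So the ordinary Sobolev norms on the ball satisfy
$$\|\psi u\|_{H^k}\le C\|u\|_{rk},\qquad\|\psi u\|_{2mk}\le C\|u\|_{H^{2mk}} .$$
By these inequalities and their duals, uniformly smoothing operators have kernels bounded in $C^\infty$ in the charts. For the same reason, the restriction of $\phi_{x,t}^*Q_t$ to the ball is $O(1)$. Let $q_a$ be its component from $E_1$ to $E_0$. The restriction changes the kernel only by a smooth kernel bounded in $C^\infty$, so both remainders are $O_{\mathcal S}(1)$. ∎

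### 6.3 Differentiable choice of parametrices

**Lemma 5.** Let $L$ be a smooth family of differential operators on the balls over a compact manifold, and let $K$ be any nonempty subset of that manifold. Suppose that operators $q_a$, $a\in K$, exist as in Lemma 4; no continuity in $a$ is assumed. Then for each $l\ge2$ there is a $C^l$ quadruple $(L,q,S_0,S_1)$ with
$$\partial_b^\alpha R_i=O\big(\operatorname{dist}(b,K)^{\,l+1-|\alpha|}\big),\qquad|\alpha|\le l.\tag{8}$$

*Proof.* The defects are affine in $(q,S_0,S_1)$. By a partition of unity we may therefore work over a bounded coordinate patch that meets $K$, with a fixed ball. Throughout, $|\alpha|\le l$.

**Step 1: Taylor parametrices.** For $a\in K$ put
$$p_a(b)=q_a\sum_{j=0}^l\big((L_a-L_b)q_a\big)^j .$$
Then
$$1-L_bp_a=\big((L_a-L_b)q_a\big)^{l+1}+\Sigma_a,\qquad 1-p_aL_b=\big(q_a(L_a-L_b)\big)^{l+1}+\Sigma_a',\tag{9}$$
where $\partial_b^\alpha\Sigma_a$ and $\partial_b^\alpha\Sigma'_a$ are $O_{\mathcal S}(1)$. By (3),
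$$\partial_b^\alpha(p_a-p_{a'})=O_{\mathcal S}(1)+O\big((|b-a|+|b-a'|)^{l+1-|\alpha|}\big).\tag{10}$$

**Step 2: frequency decomposition.** Let $\vartheta$ be a Schwartz function whose Fourier transform is 1 near 0. Let $\theta_k$ have kernel $2^{kn}\vartheta(2^k(v-v'))$ times a fixed proper cut-off equal to 1 near the diagonal. Put $\Delta_0=\theta_0$ and $\Delta_k=\theta_k-\theta_{k-1}$, so that $\sum\Delta_k=1$.

Say that a sequence *decays rapidly* if it decays faster than every power of $2^{-k}$. By Taylor's formula, $\Delta_ku$ and $\Delta_k^{\mathsf T}u$ decay rapidly in $C^\infty$, uniformly for $u$ in a bounded set. The following hold, and also with the factors reversed.

* (a) If $T=O(1)$, each $C^\infty$ seminorm of the kernel of $T\Delta_k$ grows at most like a power of $2^k$.
* (b) If $T=O_{\mathcal S}(1)$, these seminorms decay rapidly.
* (c) If $T_k=O(1)$, then $\sum T_k\Delta_k$ converges and is $O(1)$.

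Only the off-diagonal bound in (c) needs comment. For $\psi_1,\psi_2$ with disjoint supports, choose $\psi_3$ equal to 1 near $\operatorname{supp}\psi_2$ and 0 near $\operatorname{supp}\psi_1$. Then (b) applies to $(\psi_1T_k\psi_3)\Delta_k\psi_2$, and the kernel of $(1-\psi_3)\Delta_k\psi_2$ decays rapidly.

Apply (b) to the bounded subsets of $\mathcal S$ occurring in (9) and (10). This gives countably many rapidly decaying sequences. By a diagonal argument, choose a rapidly decaying sequence $\rho_k\in(0,1]$ such that each of them still decays rapidly after multiplication by $\rho_k^{-l}$. For those bounded sets, (a) and (b) show that
$$\sum_kO_{\mathcal S}(\rho_k^{-l})\Delta_k\quad\text{and}\quad\sum_kO(\rho_k)\Delta_k\quad\text{converge uniformly in }\mathcal S.\tag{11}$$

**Step 3: gluing.** Put $d(b)=\operatorname{dist}(b,K)$ and $d_k=\max(\rho_k,d)$. Take a Whitney partition of unity $\zeta_{k,i}$ at scale $d_k$ [Hö, Theorem 1.4.10]. It has bounded overlap and $|\partial^\alpha\zeta_{k,i}|\le Cd_k^{-|\alpha|}$, with constants independent of $\rho_k$. Choose $a_{k,i}\in K$ within distance $Cd_k$ of $\operatorname{supp}\zeta_{k,i}$. Define
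$$Q_k=\sum_i\zeta_{k,i}\,p_{a_{k,i}},\qquad q=\sum_kQ_k\Delta_k .$$

Near a given $b$, write $Q_k=p_a+\sum_i\zeta_{k,i}(p_{a_{k,i}}-p_a)$, where $a$ is one of the points $a_{k,i}$ that occur there. Then (10) gives
$$\partial_b^\alpha Q_k=O(1)+O_{\mathcal S}(\rho_k^{-l}).$$
By (c) and (11), $q$ is a $C^l$ family in $\mathcal P$.

By (9) we can write $1-LQ_k=Y_k+T_k$, with
$$\partial_b^\alpha Y_k=O_{\mathcal S}(\rho_k^{-l}),\qquad\partial_b^\alpha T_k=O\big(d_k^{\,l+1-|\alpha|}\big).$$
Choose $\eta_k$ equal to 1 where $d\le\rho_k$ and 0 where $d\ge2\rho_k$, with $|\partial^\alpha\eta_k|\le C\rho_k^{-|\alpha|}$. Then $1-Lq=S_1+R_1$, where
$$S_1=\sum_k(Y_k+\eta_kT_k)\Delta_k,\qquad R_1=\sum_k(1-\eta_k)T_k\Delta_k .$$
Since $\partial_b^\alpha(\eta_kT_k)=O(\rho_k)$, (11) shows that $S_1$ is a $C^l$ family in $\mathcal S$. Since $d_k=d$ on the support of $1-\eta_k$, (c) gives (8) for $R_1$.

**Step 4: the other side.** Symmetrically, $\tilde q=\sum\Delta_kQ_k$ satisfies $1-\tilde qL=\tilde S_0+\tilde R_0$, with the same properties. By (3), $q-\tilde q$ is a $C^l$ family in $\mathcal S$ plus a family satisfying (8). Hence so is $1-qL$. This defines $S_0$ and $R_0$.

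Finally, cut off the kernel of $q$ to $|v-v'|\le\varepsilon/2$, and absorb the change into the $S_i$. Then multiply the kernels of $S_i$ and $R_i$ by a cut-off that is 1 on this set and supported in $|v-v'|\le\varepsilon$. Since $L$ is local, the defining identities persist, as does (8). ∎

### 6.4 Conclusion

Since $\delta_t$ is symmetric, $(\ker\natural_{t,x})^\perp=\delta_t(\ker\natural_{1,x})^\perp$. The map $\delta_t$ acts on the Grassmannian with Lipschitz constant at most $\|\delta_t\|\|\delta_t^{-1}\|\le t^{-r}$. Thus
$$\operatorname{vol}\Gamma_t\le Ct^{-nr}.$$

Apply Lemmas 3–5 over $B\times[0,1]$ with $l=nr+1$. Let $\tilde\omega$ be the form of the resulting quadruple. This quadruple is exact along $\Gamma_t\times\{t\}$, so Proposition 2 gives
$$\int_{\Gamma_t\times\{t\}}\tilde\omega=\operatorname{ind}D .$$
On $\Gamma_t\times[0,t]$ the distance to $K$ is at most $t$, so the defects and their first derivatives are $O(t^{nr+1})$ there. Hence the restriction to $B\times\{0\}$ is admissible. By Stokes' theorem and Lemma 1,
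$$\Big|\operatorname{ind}D-\int_{\Gamma_t\times\{0\}}\tilde\omega\Big|\le C\,t\cdot t^{nr+1}\operatorname{vol}\Gamma_t\longrightarrow0 .$$

Given another admissible quadruple, interpolate linearly between the two over $B\times[0,1]$, together with $h$ and $\nabla$. Since $\sigma$ is fixed, the defects also interpolate linearly. By Lemma 1, the two integrals over $\Gamma_t$ differ by at most $C\lambda_t\operatorname{vol}\Gamma_t$, which tends to 0. This proves (1).

In the analytic case, $K$ is defined by the conditions $\natural_{t,x}(1-\Pi)=0$ and $0<t\le1$. It is therefore a relatively compact semianalytic set of dimension $n+1$. Such a set has finite $(n+1)$-volume, and its $n$-dimensional fibres $\Gamma_t$ have uniformly bounded $n$-volume [YC, Ch. 5].

The first bound and Stokes' theorem on $K$ show that $\int_{\Gamma_t}\alpha$ converges for every smooth twisted form $\alpha$. The second bound extends this to continuous $\alpha$. By the Federer–Fleming closure theorem, applied on the double cover orienting $V$, the limit $[Z]$ is an integral cycle. It is supported in $Z$.

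Since $\operatorname{vol}\Gamma_t$ is bounded above and below, admissibility means $\lambda_t\to0$. For $C^2$ families, this says that the defects and their first derivatives vanish on $Z$. Now (2) follows from (1). ∎

## 7. The fixed-point formula

In the setting of Theorem A, let a compact Lie group act on $M$ and the $E_i$, preserving the filtration and commuting with $P$. Embed $V$ equivariantly in $M\times\mathbb R^N$, where $\mathbb R^N$ is an orthogonal representation. Make all other choices invariant by averaging.

Fix a group element $g$. Choose coordinates so that its fixed subspace is $\mathbb R^{N_0}\subset\mathbb R^N$, and take $\varepsilon$ small in terms of $g$. Over the fixed set $M^g$, define $\mathbb A$ and $\Theta$ using only $w\in(V^\perp)^g$ and only $\chi_j,\tau_j$ with $j\le N_0$. With the convention $\Theta^0=e$, put
$$\omega_g=\frac1{N_0!}\int_{(V^\perp)^g/M^g}\operatorname{Tr}\Big(g\,\big[\Theta^{N_0}-e_\infty\mathbb A^{2N_0}\big]_\tau\Big).$$

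**Theorem C.** $\displaystyle\operatorname{tr}(g|\ker P)-\operatorname{tr}(g|\operatorname{coker}P)=\int_{M^g}\omega_g .$

*Proof.* We check Lemma 1, Proposition 2 and §5 with $g$ inserted.

The trace now integrates kernels over the points $(g^{-1}v,v)$. On the support of any word we have $|g^{-1}v-v|\le C\varepsilon$. For equivariant $F$ this gives $|gF-F|\le C\varepsilon$, which bounds the components $F_j$ with $j>N_0$. The letters containing $\tau_j$ bound the other components, as before. So the integrand is supported in $|v|+|w|\le C\varepsilon$.

The element $g$ commutes with $\mathbb A$ and $e$, so $\operatorname{Tr}(g\,\cdot)$ is still cyclic. It vanishes on commutators with $\chi_j$, because $\chi_j(g^{-1}v)=\chi_j(v)$. The proof of Lemma 1 therefore shows that $\omega_g$ is closed.

In Proposition 2, take $P,Q$ invariant, and take an equivariant embedding $\iota$ (Mostow–Palais). All the homotopies are then equivariant, and only the added fixed coordinates contribute new step functions.

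In Step 3, $z=\iota(x)+w$ parametrises a tubular neighbourhood of $\iota(M^g)$ in the fixed subspace. The trace on $M$ involves only points $y$ with $\operatorname{dist}(gy,y)\le C\varepsilon$ and $|z-\iota(y)|\le C\varepsilon$. For small $\varepsilon$ it thus vanishes when $z$ lies outside this neighbourhood. Integrating over the whole fixed subspace gives $\operatorname{Tr}\big(g(e-e_\infty)\big)$, which is the left side of the theorem [AB].

Finally, repeat §5 with an invariant splitting and connection, and with $\mathbb P$ and $\mathbb Q$ averaged over the group. ∎

## References

* [AMY] I. Androulidakis, O. Mohsen, R. Yuncken, *A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer–Nourrigat conjecture*, arXiv:2201.12060.
* [AB] M. Atiyah, R. Bott, *A Lefschetz fixed point formula for elliptic complexes I*, Ann. of Math. 86 (1967).
* [ASS] J. Avron, R. Seiler, B. Simon, *Charge deficiency, charge transport and comparison of dimensions*, Comm. Math. Phys. 159 (1994).
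* [BvE] P. Baum, E. van Erp, *K-homology and index theory on contact manifolds*, Acta Math. 213 (2014).
* [CM] A. Connes, H. Moscovici, *Cyclic cohomology, the Novikov conjecture and hyperbolic groups*, Topology 29 (1990).
* [DH] S. Dave, S. Haller, *Graded hypoellipticity of BGG sequences*, Ann. Global Anal. Geom. 62 (2022).
* [ENN] G. Elliott, T. Natsume, R. Nest, *The Atiyah–Singer index theorem as passage to the classical limit in quantum mechanics*, Comm. Math. Phys. 182 (1996).
* [Ew] E. Ewert, *Pseudodifferential operators on filtered manifolds as generalized fixed points*, arXiv:2110.03548.
* [GK] M. Goffeng, A. Kuzmin, *Index theory of hypoelliptic operators on Carnot manifolds*, arXiv:2203.04717.
* [GvE1] A. Gorokhovsky, E. van Erp, *The Heisenberg calculus, index theory and cyclic (co)homology*, arXiv:2010.02884.
* [GvE2] A. Gorokhovsky, E. van Erp, *Cyclic cohomology and the extended Heisenberg calculus of Epstein and Melrose*, arXiv:2204.11182.
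* [GvE3] A. Gorokhovsky, E. van Erp, *An equivariant index theorem for the Heisenberg calculus*, arXiv:2611.31538.
* [HL] R. Harvey, H. B. Lawson, *Singularities and Chern–Weil theory II: geometric atomicity*, Duke Math. J. 119 (2003).
* [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
* [Mo1] O. Mohsen, *Index theorem for inhomogeneous hypoelliptic differential operators*, arXiv:2001.00488.
* [Mo2] O. Mohsen, *On the index of maximally hypoelliptic differential operators*, arXiv:2201.13049.
* [Mo3] O. Mohsen, *Tangent groupoid and tangent cones in sub-Riemannian geometry*, Duke Math. J. 173 (2024).
* [NSW] A. Nagel, E. Stein, S. Wainger, *Balls and metrics defined by vector fields I*, Acta Math. 155 (1985).
* [PR] D. Perrot, R. Rodsphon, *An equivariant index theorem for hypoelliptic operators*, arXiv:1412.5042.
* [Ro] J. Roe, *Coarse cohomology and index theory on complete Riemannian manifolds*, Mem. Amer. Math. Soc. 104 (1993).
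* [vE] E. van Erp, *The Atiyah–Singer index formula for subelliptic operators on contact manifolds I, II*, Ann. of Math. 171 (2010).
* [vEY] E. van Erp, R. Yuncken, *A groupoid approach to pseudodifferential calculi*, J. Reine Angew. Math. 756 (2019).
* [YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
* [Yo] J. Yorke, *Periods of periodic solutions and the Lipschitz constant*, Proc. Amer. Math. Soc. 22 (1969).
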